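# Edge universality for random lifts and for regular graphs of logarithmic girth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huang, McKenzie and Yau proved that the extreme eigenvalues of a uniform random $d$-regular graph have Tracy–Widom fluctuations. We extend their theorem to random lifts of any finite connected graph with more edges than vertices, regular or not, and to random bipartite biregular graphs. In every case we may also condition on girth at least $c\log n$. It follows that every finite connected graph has a two-sided Ramanujan $n$-lift for all large $n$, and that Ramanujan graphs of logarithmic girth exist in every degree $d\ge3$.

## 1. Introduction

### Previous results

Fix $d\ge3$. Huang, McKenzie and Yau [HMY] proved that the extreme nontrivial eigenvalues of a uniform simple $d$-regular graph converge to the Airy$_1$ point process. Hence about 69% of these graphs are Ramanujan. Later work on the same ensemble treats edge eigenvectors [HHY] and bulk statistics [OA1, HHW]. Bourgade and Huang [BH] characterized the Airy process by its loop equations, which simplifies the proof in [HMY]. A deterministic construction of Ramanujan graphs of every degree is given in [OA2].

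Less is known for lifts of a fixed graph. Let $\rho$ be the spectral radius of its universal cover.

* The new eigenvalues of a random lift have modulus at most $\rho+o(1)$ [BC], with quantitative bounds in [CGTV]. Huang and Xu [HX] proved a local law and eigenvector delocalization for simple base graphs of minimum degree at least three. These results do not determine the edge fluctuations.
* Every loopless graph has an $n$-lift whose new eigenvalues are at most $\rho$ [MSS, HPS]. Unless the base is bipartite, this bound is one-sided.
* The two-sided statement for $n=2$, the Bilu–Linial conjecture, is false [Xu, Be]. Xu [Xu, §8] asks whether every connected regular graph has a two-sided Ramanujan lift with some number $n\ge2$ of sheets.

Ramanujan graphs of logarithmic girth are known when $d-1$ is a prime power [LPS, Ma, Mo]. For other degrees I know only of near-Ramanujan graphs of large girth, as in [Pa].

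### The model and the new results

Graphs may have loops and multiple edges. A *port* is a half-edge $e$, viewed as a directed edge from its vertex $o(e)$ to $t(e)$. Its reversal is $\bar e$.

Fix a finite connected graph $B$ with more edges than vertices. Colour its ports so that the colour of $e$ determines both the colour of $\bar e$ and the multiset of colours at $o(e)$. This multiset is the *type* of the vertex.

To form a *configuration of size $n$*, take $n$ copies of each vertex of $B$, with its ports. Then pair all the ports, so that a port coloured like $e$ is paired with a port coloured like $\bar e$. This gives a graph on $N=n|V(B)|$ vertices, with adjacency matrix $A$. The functions that depend only on the type form an $A$-invariant subspace. The eigenvalues on its orthogonal complement are called *new*. There are three main examples.

1. If all colours are distinct, the configurations are the $n$-lifts of $B$. A bouquet of loops gives the permutation model.
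2. If $B$ is $d$-regular, with one or two vertices and a single colour, we get the configuration model. Conditioned on girth at least 3, it is the ensemble of [HMY].
3. If $B$ is bipartite and biregular, with one colour for each side, we get random bipartite biregular graphs.

Call the model *bipartite* if the types can be given signs so that every edge of $B$ joins opposite signs. In that case the new spectrum is symmetric. Example 2 is not bipartite in this sense.

Let $\rho$ be the spectral radius of the universal cover of $B$. By Lemma 3 below, its density of states is asymptotic to $\frac\alpha\pi\sqrt{\rho-x}$ as $x\uparrow\rho$, for some $\alpha>0$. In the $d$-regular case, $\rho=2\sqrt{d-1}$ and $\alpha=d(d-1)^{1/4}/(d-2)^2$.

**Theorem 1.** There is $c>0$, depending only on the coloured graph $B$, with the following property. Let $1\le\gamma_n\le c\log n$, and choose a configuration of size $n$ uniformly among those of girth at least $\gamma_n$. Let $\lambda_1^\pm\ge\lambda_2^\pm\ge\cdots$ be the new eigenvalues of $\pm A$.

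1. For each sign and each fixed $k$, the vector $\big((\alpha N)^{2/3}(\lambda_i^\pm-\rho)\big)_{i\le k}$ converges in law to the $k$ largest points of the Airy$_1$ process.
2. If the model is not bipartite, the two vectors are asymptotically independent.
3. For each $\epsilon>0$, with probability $1-O(n^{-0.9})$ all new eigenvalues have modulus at most $\rho+n^{-2/3+\epsilon}$.

Call a configuration *Ramanujan* if its new eigenvalues lie in $[-\rho,\rho]$. Let $F_1$ be the Tracy–Widom distribution function.

**Corollary 2.** The probability of being Ramanujan tends to $F_1(0)\approx0.83$ in bipartite models, and to $F_1(0)^2\approx0.69$ otherwise. In particular:

* Every finite connected graph has a Ramanujan $n$-lift for every sufficiently large $n$.
* For each $d\ge3$, about 69% of the $d$-regular graphs on $N$ vertices with girth at least $c_d\log N$ are Ramanujan.
* For $d_1\ge2$ and $d_2\ge3$, about 83% of the large bipartite $(d_1,d_2)$-biregular graphs have second eigenvalue at most $\sqrt{d_1-1}+\sqrt{d_2-1}$.

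The first item answers Xu's question. For base graphs with at most one cycle it is trivial, since their spectral radius equals $\rho$.

Example 2 with $\gamma_n=3$ recovers the limit theorem of [HMY]. I do not extend their convergence rate or their bulk rigidity.

### Method and credit

We use a resolvent $R$ indexed by ports. It is related to the weighted Ihara–Bass formulas of [An]. When a few vertices are inserted into the graph, the second-order expansion of an off-diagonal entry of $R$ contains no square of a diagonal entry. Such squares are one reason for the iteration in [HMY]. Here a single insertion gives the loop equations.

Switchings and expansion around the tree come from [BHY, HY, HMY], and the use of microscopic loop equations from [HMY, BH]. The only deep result used without proof is the convergence criterion of [BH], stated in §8.

**Conventions.** Constants may depend on $B$ and its colouring. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(n^{-k})$ for every fixed $k$. We write $X\prec\sigma$, or $X=O_\prec(\sigma)$, if $|X|\le n^\epsilon\sigma$ w.o.p. for every fixed $\epsilon>0$. Estimates are uniform in the spectral parameter. All our random variables are bounded by $n^C$, so we omit the contributions of these exceptional events to expectations. Functions on ports or vertices also denote diagonal matrices.

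## 2. The universal cover

Write $e\to f$ if $o(f)=t(e)$ and $f\ne\bar e$. Let $K_{ef}=1_{e\to f}$ be the non-backtracking matrix.

For $z\notin[-\rho,\rho]$, let $g_v(z)$ be the diagonal entry of $(z-A)^{-1}$ on the universal cover at a vertex above $v$. Let $\zeta_e(z)$ be the diagonal entry at $t(e)$ for the branch beyond $e$. Put $\tau_e=1-\zeta_e\zeta_{\bar e}$. The Schur complement formula gives

$$\frac1{\zeta_e}=z-(K\zeta)_e,\qquad \frac1{g_v}=z-\sum_{o(e)=v}\zeta_e,\qquad \zeta_e=\tau_e\,g_{t(e)}.\tag{2.1}$$

These functions depend only on colours and types. Set

$$m_*=\frac1{|V(B)|}\sum_vg_v,\qquad \mathcal L(z)=\zeta(z)^2K,\qquad u=\sqrt{z-\rho},$$

with the principal square root.

**Lemma 3.** Near $\rho$, the functions $\zeta,g$ are analytic in $u$ with real coefficients. At $\rho$, all of $\zeta,g,\tau$ are positive. Write $\zeta(z)=\zeta(\rho)-ru+O(u^2)$ and $\mathcal L=\mathcal L(\rho)$. In the following, $\zeta,g,\tau$ are evaluated at $\rho$.

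1. We have $m_*(z)=m_*(\rho)-\alpha u+O(u^2)$, where $\alpha=|V(B)|^{-1}\sum_eg_{o(e)}^2r_e>0$.
2. The number $1$ is an algebraically simple eigenvalue of $\mathcal L$, with right eigenvector $r$ and left eigenvector $l_e=r_{\bar e}/\tau_e^2$. The spectral radius of $\zeta^4K$ is less than $1$.
3. We have $l^T(I-\mathcal L(z))r=2\varkappa u+O(u^2)$, where
$$\varkappa=\sum_el_e\zeta_e^2g_{t(e)}\sum_{e\to f,\ e\to h,\ f\ne h}r_fr_h>0.$$
4. If the model is not bipartite, $I+\mathcal L$ is invertible on vectors that depend only on the colour.

*Proof.* The first part follows the Drmota–Lalley–Woods argument [FS, §VII.6]. The *core* of $B$ is obtained by repeatedly deleting leaves. It is not a cycle, so the block of $K$ on the core is irreducible. The matrix $K$ is block triangular, and its other diagonal blocks are nilpotent.

For real $z>\rho$, the functions $\zeta,g,\tau$ are positive, $\zeta$ is decreasing, and $\zeta_e<z$ by (2.1). So $\zeta$ has a finite positive limit at $\rho$. Differentiating (2.1) gives $(I-\mathcal L(z))(-\partial_z\zeta)=\zeta^2$. Hence $\mathcal L(z)$ has spectral radius less than $1$, and $\mathcal L$ has spectral radius at most $1$.

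Let $p$ be the Perron vector of the core block of $\mathcal L$. On the core, $\zeta_e^4\sum_{e\to f}p_f^2\le p_e^2$, with strict inequality when $e$ has at least two successors. So $\zeta^4K$ has spectral radius less than $1$. Thus $\prod\zeta_e<1$ along a cycle in either direction, and some $\tau_e$ is positive at $\rho$. Since $\tau_e=\zeta_e/g_{t(e)}=\zeta_{\bar e}/g_{o(e)}$ and $B$ is connected, all $\tau_e$ and $1/g_v$ are positive at $\rho$.

If $\mathcal L$ had spectral radius less than $1$, the implicit function theorem would continue every $g_v$ analytically across $\rho$. This is impossible, since $\rho$ lies in the spectrum of the cover. So $1$ is a simple eigenvalue. It has nonnegative right and left eigenvectors $r_0,l_0$, both positive on the core.

The Jacobian in $(\zeta,z)$ of the system $\zeta=1/(z-K\zeta)$ is $(I-\mathcal L,\ \zeta^2)$. It has full rank because $l_0\cdot\zeta^2>0$. Hence the nearby solutions form an analytic curve $\zeta=\zeta(\rho)-tr_0+O(t^2)$, $z=\rho+O(t^2)$. Expanding to second order and pairing with $l_0$ gives

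$$(z-\rho)\,l_0\cdot\zeta^2=t^2\,l_0\cdot\zeta^3(Kr_0)^2+O(t^3).$$

So $t$ is analytic in $u$. By monotonicity of $\zeta$, the vector $r$ is a positive multiple of $r_0$. Item 1 now follows from (2.1).

For the stated $l$,

$$(l^T\mathcal L)_f=g_{o(f)}^2(Kr)_{\bar f}=g_{o(f)}^2r_{\bar f}/\zeta_{\bar f}^2=l_f.$$

This completes item 2.

For item 3, direct expansion gives $l^T(I-\mathcal L(z))r=2u\sum_el_er_e^2/\zeta_e+O(u^2)$. On the other hand, $\varkappa=\sum_vg_v^3\sum r_er_fr_h$, where the inner sum is over ordered triples of distinct ports at $v$. The sum of $r$ over the ports at $o(e)$ other than $e$ is $s_e=r_{\bar e}/\zeta_{\bar e}^2$. Therefore

$$\varkappa=\sum_eg_{o(e)}^3(r_es_e^2-r_e^2s_e)=\sum_e\frac{r_e^2r_{\bar e}}{\tau_e^3}\Big(\frac1{\zeta_e}-\zeta_{\bar e}\Big)=\sum_e\frac{l_er_e^2}{\zeta_e}>0.$$

In the second step we exchanged $e$ and $\bar e$ in the first term.

For item 4, suppose that $\mathcal Lx=-x$, where $x\ne0$ depends only on the colour. By the equality case of Perron–Frobenius, after scaling we have $x_e=\epsilon_er_e$ on the core. Here $\epsilon_e=\pm1$, and $\epsilon_f=-\epsilon_e$ whenever $e\to f$. The product $\epsilon_e\epsilon_{\bar e}$ is preserved along $e\to f$, so it is constant. At a core vertex of degree at least three it equals $-1$. Hence $\epsilon_e$ depends only on the type of $o(e)$, and it alternates across core edges. Extend it by alternation along the attached trees. A type determines the distance to the core and the type of the nearest core vertex, so the model is bipartite. ∎

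Let $L=\lfloor c\log n\rfloor$. Choose $c$ so small that the finitely many combinatorial factors $C^L$ below are at most $n^{1/1000}$. This is the $c$ of Theorem 1, and we may assume that $\gamma=\gamma_n$ is an integer at most $L+1$. Then fix a large constant $C_0$, exceeding the maximum degree, and put

$$\mathbb D=\{z=E+i\eta:\ \rho-n^{-1/2}\le E\le C_0,\ \ n^{-3/4}\le\eta\le C_0\},\qquad y=\operatorname{Im}u.$$

The expansion of $\zeta$ in $1/z$ has nonnegative coefficients, so $|\zeta(z)|\le\zeta(|z|)$ for $|z|>\rho$. Use this away from $\rho$, and Lemma 3 near $\rho$. It follows that on $\mathbb D$ the functions $g,\tau,\tau^{-1}$ are bounded, $|\zeta_e(z)|\le\zeta_e(\rho)+o(1)$, and

$$\eta+|\operatorname{Im}g_v|\le Cy,\qquad |\partial_z\zeta|+\|(I-\mathcal L(z))^{-1}\|\le C/|u|.\tag{2.2}$$

By Lemma 3(2), there is also $c_0>0$ such that

$$|\zeta_{e_1}\cdots\zeta_{e_k}|\le Ce^{-c_0k}\quad\text{whenever }e_1\to\cdots\to e_k.\tag{2.3}$$

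## 3. The port resolvent

For a configuration, let $J$ be the pairing of the ports and let $\iota$ be the vertex–port incidence matrix. Then $A=\iota J\iota^T$. We use $K$ and $\to$ for configurations as well.

Let $\Pi$ be the orthogonal projection onto port functions that depend only on the colour, or onto vertex functions that depend only on the type. Its entries are $O(1/n)$. It commutes with $J,\iota,\zeta,g$.

To treat both edges at once, fix a sign $\varsigma=\pm1$. Define

$$G=(z-\varsigma A)^{-1}(I-\Pi),\qquad m=\tfrac1N\operatorname{Tr}G,$$

$$D=\varsigma J-\zeta,\qquad R=D(I-\Pi)+D\iota^TG\iota D.$$

The matrix $R$ is symmetric and $R\Pi=0$.

Let $\Sigma_{ab}=g_v$ if $a\ne b$ are ports at the same vertex $v$, and $\Sigma_{ab}=0$ otherwise. From (2.1) and the inversion of the $2\times2$ blocks of $D$,

$$z-\varsigma A=g^{-1}-\iota D\iota^T,\qquad D^{-1}-\iota^Tg\iota=\varsigma\tau^{-1}J-\Sigma.$$

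The Woodbury formula therefore gives

$$(\varsigma\tau^{-1}J-\Sigma)R=I-\Pi,\qquad G=g(I-\Pi)+g\iota R\iota^Tg,\qquad g\iota R=G\iota D.\tag{3.1}$$

Since $\tau J\Sigma=\zeta K$, the first identity reads

$$R=\varsigma\tau J(I-\Pi)+\varsigma\zeta KR.\tag{3.2}$$

Using (3.2) in each index gives

$$R_{aa}=\zeta_a^2\sum_{a\to b,\ a\to b'}R_{bb'}+O(1/n).\tag{3.3}$$

We need three kinds of averages.

* $Q_e$ is the average of $R_{aa}$ over ports $a$ coloured like $e$. We write $Q=(Q_e)$.
* For distinct $f,h$ at one vertex, $Q_{fh}$ is the average of $R_{ab}$ over distinct ports $a,b$ at a common vertex, coloured like $f,h$.
* $T_{fh}(z,z_1)$ is the average of $R_{ab}(z)R_{ab}(z_1)$ over all ports $a,b$ coloured like $f,h$.

Averaging (3.3) and (3.1) gives

$$\big((I-\mathcal L(z))Q\big)_e=\zeta_e^2\sum_{e\to f,\ e\to h,\ f\ne h}Q_{fh}+O(1/n),\tag{3.4}$$

$$m-m_*=\frac1{|V(B)|}\sum_vg_v^2\Big(\sum_{e\text{ at }v}Q_e+\sum_{f\ne h\text{ at }v}Q_{fh}\Big)+O(1/n).\tag{3.5}$$

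Let $R_v$ be the block of $R$ on the ports at $v$. Put

$$\Lambda=\max\{|Q_e|,|Q_{fh}|\},\qquad \Theta=\frac1N\sum_v\min(\|R_v\|,1).$$

Write $\mathbf e_a$ for basis vectors. The Ward identity $\|G\mathbf e_v\|^2=|\operatorname{Im}G_{vv}|/\eta$, together with (2.2), (3.1) and (3.5), yields

$$\|R\mathbf e_a\|^2\le\frac C\eta\big(y+\|R_{o(a)}\|+\|R_{t(a)}\|\big),\qquad \|R\|_{HS}^2+\|G\|_{HS}^2\le\frac{Cn}\eta(y+\Lambda).\tag{3.6}$$

Changing $O(1)$ edges or vertices changes $R$ and $G$ by matrices of rank $O(1)$ and norm $O(1/\eta)$. Hence

$$\text{such a change moves each of }\Theta,\ m,\ Q_e,\ Q_{fh}\text{ by }O(1/(n\eta)).\tag{3.7}$$

## 4. Switchings and an entrywise bound

Let $\mathbb P$ be the uniform law on configurations of girth at least $\gamma$. The results of this section also hold, with the same parameters, for configurations of size $n-O(1)$.

A *switching* conjugates $J$ by the transposition of two ports of the same colour. Call it *far* if their vertices are at distance greater than $L+2$. If a far switching creates a cycle of length at most $L$, that cycle uses both new edges, and each removed edge lay on a shorter cycle. So far switchings preserve the girth condition. This use of switchings is as in [MWW].

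Call a configuration *tame* if each ball of radius $L$ contains at most one cycle.

**Lemma 4.**

1. W.o.p., at most $n^{1/20}$ vertices have a cycle in their ball of radius $4L$.
2. The configuration is tame with probability at least $1-n^{-0.9}$.
3. At least a fraction $\exp(-n^{1/10})$ of all configurations have girth at least $\gamma$.

*Proof.* First assume that the class is nonempty. Condition on at most $\sqrt n$ prescribed pairs, and consider a further pair $\{a,b\}$. Each configuration containing it admits at least $n/2$ far switchings $(a,a')$ that avoid the prescribed pairs. The result determines $a'$, which is the new partner of $b$. So $\{a,b\}$ has conditional probability at most $2/n$. Thus any $j\le\sqrt n$ given pairs are present with probability at most $(2/n)^j$.

The expected number of sets of $k=\lceil n^{1/50}\rceil$ disjoint cycles of length at most $8L+1$ is then at most $C^{Lk}/k!$. So w.o.p. a maximal disjoint family has fewer than $k$ members. Every such cycle meets this family, which gives item 1.

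A configuration that is not tame contains a connected subgraph of minimum degree two with $j=O(L)$ vertices and $j+1$ edges. There are $O(L^3)$ shapes for it, and the expected number of copies is at most $C^L/n$. This gives item 2.

For item 3, which also proves nonemptiness, take a configuration satisfying item 1 with $\gamma=1$. Switch an edge on a cycle of length at most $L$ with a far edge on no such cycle. This creates no such cycle, and it reduces the number of edges lying on one. After $O(n^{1/20})$ steps the girth exceeds $L$. Each outcome arises from at most $n^{O(n^{1/20})}$ configurations. ∎

The next lemma turns an averaged bound into an entrywise bound.

**Lemma 5.** There is $0<c_1\le1/1000$ such that, with $\delta=n^{-c_1}$, the following implication holds w.o.p. for each $z\in\mathbb D$. If the configuration is tame and $\Theta(z)\le n^{-1/20}$, then:

**(P)** All entries of $R$ are $O(1)$. Moreover $|R_{ab}-\varsigma\tau_aJ_{ab}|\le\delta$, unless some non-backtracking walk with between $2$ and $L$ directed edges starts with $a$ and ends with $Jb$.

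*Proof.* Put $M=1+\max|R_{ab}|$. Fix $a,b$, and condition on the edges with an endpoint at distance less than $L$ from $o(a)$. Let $\mathcal I$ be the set of their ports, and let $\partial$ be the set of remaining ports at their endpoints. Both sets have size at most $n^{1/1000}$.

*Claim.* For fixed $k$ and distinct $x_1,\dots,x_k\in\partial$, the event

$$\Theta\le n^{-1/20}\quad\text{and}\quad|R_{x_ib}|>n^{-1/100}M\ \text{ for all }i\le k\tag{4.1}$$

has conditional probability at most $C_kn^{-k/100}$.

Assume the claim. Outside an event of probability $C_kn^{2-k/200}$, there is no choice of $a,b,x_1,\dots,x_k$ for which (4.1) holds.

Iterate (3.2) from $a$, stopping each walk when it reaches $\partial$. A graph with at most one cycle has at most three non-backtracking walks of a given length between two given ports. So in a tame configuration the expansion converges, by (2.3), and

$$R_{ab}=\varsigma\tau_b\sum_{\substack{a=a_0\to\cdots\to a_j=Jb\\ \text{within }\mathcal I}}\ \prod_{i<j}(\varsigma\zeta_{a_i})+\sum_{x\in\partial}O(e^{-c_0L})R_{xb}+O(|\mathcal I|/n).$$

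The first term is $O(1)$. If there is no walk as in (P), it equals $\varsigma\tau_aJ_{ab}+O(e^{-c_0L})$. The second term is at most $C(ke^{-c_0L}+n^{-1/200})M$. Maximizing over $a,b$ gives $M\le C+o(M)$, so $M=O(1)$. Property (P) follows with $c_1=\min(cc_0/2,1/1000)$, and $k$ was arbitrary.

*Proof of the claim.* Choose $x_1',\dots,x_k'$ independently, with $x_i'$ uniform among the ports coloured like $x_i$. When the $2k$ ports are distinct, let $\pi$ be the product of the transpositions $(x_i\,x_i')$.

Start from any configuration $\tilde J$ in the conditioned class. With probability at least $1/2$, the ports are distinct, and the $k$ switchings, done in turn, are far and avoid $\mathcal I$. Then $\pi\tilde J\pi$ is again in the class. By double counting, it suffices to fix $J$ and to bound the probability that $\tilde J=\pi J\pi$ satisfies (4.1). By (3.7), we may assume that $\Theta(J)\le2n^{-1/20}$.

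Let $R,\tilde R$ belong to $J,\tilde J$, and put $\psi=\pi\tilde R\mathbf e_b$. Then $\psi(x_i')=\tilde R_{x_ib}$. The resolvent identity and (3.1) give

$$\psi=R\,\mathbf e_{\pi b}+R(\pi\Sigma\pi-\Sigma)\psi.$$

Thus $\psi$ is a combination of the columns $R\mathbf e_x$, with coefficients $O(\tilde M)$. Here $x$ ranges over the ports at $o(b)$, at the vertices $o(x_i)$, and at the vertices $v_i=o(x_i')$. Also $\|\psi\|\le C\tilde M/\sqrt\eta$ by (3.6).

Put $\theta=n^{-1/50}$. Call a vertex $v$ *typical* if $\|R_w\|\le\theta$ for $w=v$ and for all neighbours $w$ of $v$. By Markov's inequality, each $v_i$ is atypical with probability at most $\theta$. For a port $x$ at a typical vertex, (3.6) gives $\|R\mathbf e_x\|^2\le C/\eta$.

Fix the set $I$ of indices for which $v_i$ is to be typical, and fix the ports $x_i'$ with $i\notin I$. Let $\mathcal V$ be the span of the columns of $R$ at $o(b)$, at all $o(x_i)$, and at the $v_i$ with $i\notin I$. Then $\dim\mathcal V\le C_k$ and

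$$\psi=\psi_0+\sum_{i\in I}\sum_{x\text{ at }v_i}O(\tilde M)\,R\mathbf e_x,\qquad\psi_0\in\mathcal V,\quad\|\psi_0\|\le C_k\tilde M/\sqrt\eta.$$

Call $i\in I$ *heavy* if the projection of $\mathbf e_{x_i'}$ onto $\mathcal V$ has norm greater than $\theta\sqrt\eta$. The squared norms of these projections sum to $\dim\mathcal V$. So $i$ is heavy with probability at most $C_k/(n\eta\theta^2)\le\theta$.

Call distinct $i,j\in I$ *linked* if $|R_{xx'}|>\theta$ for some $x$ at $v_i$ and some $x'$ at $v_j$. Given a typical $v_i$, this has probability at most $C/(n\eta\theta^2)\le\theta$.

If $i\in I$ is neither heavy nor linked to another index, then $|\psi(x_i')|\le C_k\theta\tilde M$, and (4.1) fails. So under (4.1) every isolated point of the link graph is heavy. In a spanning forest of the link graph, the number of edges plus the number of isolated points is at least $|I|/2$. Expose the $x_i'$ outwards from the roots, and sum over forests and over $I$. The total probability is at most

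$$C_k\sum_I\theta^{k-|I|}\theta^{|I|/2}\le C_k'\theta^{k/2}.\qquad∎$$

## 5. Inserting vertices

Fix a configuration $H$ of constant size $q$ that is a disjoint union of two simple configurations. One exists by Lemma 4(3). Write $j$ for its pairing.

Let $\mathcal G'$ be a configuration of size $n-q$. For each edge $\{e,je\}$ of $H$, choose an edge $\{b_e,b_{je}\}$ of $\mathcal G'$, with $b_e$ coloured like $e$. Choose these edges distinct. Delete them, add the vertices of $H$, and pair each port $e$ with $b_{je}$. This gives a configuration $\mathcal G$ of size $n$. The construction is a bijection onto the configurations with no edge inside the added vertex set. From now on, primes denote quantities computed in $\mathcal G'$.

Call the insertion *separated* if, after the deletions, the balls of radius $3L$ around the vertices $o(b_e)$ are disjoint trees. In that case every ball of radius $L$ that contains some $o(b_e)$ is a tree, both in $\mathcal G$ and in $\mathcal G'$. Hence $\mathcal G$ is tame with girth at least $\gamma$ if and only if $\mathcal G'$ is.

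Let $\mathbf P,\mathbf E$ refer to the uniform law on separated insertions with these two properties. Separation holds whenever the chosen locations have tree neighbourhoods of radius $4L$ and are at mutual distance greater than $8L$. So Lemma 4(1) gives two averaging rules. Each holds w.o.p., up to $O(n^{-0.9})$ in total variation.

* **(A)** Given the isomorphism class of $\mathcal G$, the vertices of $H$ are independent uniform vertices of their types, with uniform colour-preserving labellings of their ports.
* **(B)** Given $\mathcal G'$, the chosen edges are independent, and each $b_e$ is uniform in its colour.

A *statistic* is a function of the isomorphism class of $\mathcal G$. The same counting shows that the law of a statistic under $\mathbf P$ is within $O(n^{-0.9})$ of its law under $\mathbb P$. It also shows that statements holding w.o.p. for either size under $\mathbb P$ hold w.o.p. under $\mathbf P$. **We work under $\mathbf P$ from now on.**

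Let $U$ be the matrix with columns $\mathbf e_{b_e}$. Define the following matrices on the ports of $H$:

$$\Xi=\varsigma\tau^{-1}j,\qquad\Omega=\Sigma-\Xi,\qquad Y=U^TR'U-\Xi^{-1},\qquad Z=R|_{H\times H}.$$

Put $\Upsilon=\|Y\|+\sum_e\|R'_{o(b_e)}\|$.

**Lemma 6.** If (P) holds for $\mathcal G$ and $\mathcal G'$, then $\Upsilon\le C\delta$ and

$$Z=Y+Y\Omega Y+O(\delta\Upsilon^2+1/n).\tag{5.1}$$

On the ports of $\mathcal G'$ we have, entrywise,

$$R=R'+R'U\,\Omega(I-Y\Omega)^{-1}U^TR'+O(1/n).\tag{5.2}$$

Consequently

$$\frac1n\sum_{v\in\mathcal G'}\|R_v-R_v'\|+|m-m'|+|Q_e-Q_e'|+|Q_{fh}-Q_{fh}'|\le C\,\frac{y+\Upsilon}{n\eta}.\tag{5.3}$$

*Proof.* Separation excludes the walks in (P) for all entries occurring in $\Upsilon$. So $\Upsilon\le C\delta$.

Split a column $R\mathbf e_x$ into its part $\psi$ on $\mathcal G'$ and its part $\chi$ on $H$. Split $\mathbf e_x=(\mathbf f',\mathbf f)$ in the same way. The first identity in (3.1) becomes

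$$\Xi U^T\psi-\Sigma\chi=\mathbf f+O(1/n),$$

$$(\varsigma\tau^{-1}J'-\Sigma)\psi+U\Xi(\chi-U^T\psi)=\mathbf f'+(\text{a function of the colour}).$$

The first equation says that $U^T\psi=\chi+\Xi^{-1}(\Omega\chi+\mathbf f)+O(1/n)$. Apply $R'$ to the second. The colour averages of $\psi$ are $O(1/n)$ because $\Pi R=0$. We obtain, entrywise,

$$\psi=R'\mathbf f'+R'U(\Omega\chi+\mathbf f)+O(1/n).$$

Comparing the two expressions for $U^T\psi$ gives

$$\chi=U^TR'\mathbf f'+Y(\Omega\chi+\mathbf f)+O(1/n).$$

For $x$ in $H$, this yields $Z=(I-Y\Omega)^{-1}Y+O(1/n)$, and hence (5.1). For $x$ in $\mathcal G'$, it yields (5.2). Finally, (5.3) follows from (5.2), Cauchy–Schwarz, (3.5) and (3.6). ∎

Call a set of parameters in $\mathbb D$, possibly depending on $n$, *good* if $\Theta(z)\le n^{-1/15}$ w.o.p., uniformly on the set. On a good set, (3.7) and Lemma 5 give (P) for both $\mathcal G$ and $\mathcal G'$ w.o.p. Lemma 4(1) then gives $\Lambda\prec\delta$.

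**Lemma 7.** Let $z$ lie in a good set. Let $F$ be a statistic and $F'$ a function of $\mathcal G'$. For distinct ports $f,h$ at a vertex $v$ of $H$,

$$\begin{aligned}\mathbf E[FQ_{fh}]={}&g_v\,\mathbf E\big[F'\big(Q_f'Q_h'+T_{fh}'(z,z)\big)\big]+\mathbf E[(F-F')Z_{fh}]\\&+O\big(\mathbf E[(|F|+|F'|)(\delta\Upsilon^2+n^{-0.9})]\big).\end{aligned}\tag{5.4}$$

*Proof.* By (A), we may replace $Q_{fh}$ by $Z_{fh}$. Write $F=F'+(F-F')$. In $\mathbf E[F'Z_{fh}]$, use (5.1) and average by (B). Since $R'\Pi'=0$, the entry $Y_{fh}$ has mean zero.

For the same reason, $Y_{fi}\Omega_{ik}Y_{kh}$ has mean zero unless one of $i,k$ lies on the edge of $f$ and the other on the edge of $h$. As $H$ is simple, $\Omega_{ik}\ne0$ then forces $\{i,k\}=\{f,h\}$. The surviving terms are $g_v(Y_{ff}Y_{hh}+Y_{fh}^2)$. Their mean is $g_v(Q_f'Q_h'+T_{fh}')$. ∎

## 6. The local law and the absence of outliers

Put

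$$\Psi=\sqrt{\frac y{n\eta}}+\frac1{n\eta}+n^{-0.45}.$$

This is at most $Cn^{-1/8}$ on $\mathbb D$. It is nonincreasing in $\eta$, because $y/\eta=1/(2\operatorname{Re}u)$.

In the next two lemmas, $z$ lies in a good set and $\sigma$ is deterministic, with

$$\Psi\le\sigma\le\delta,\qquad\Lambda\prec\sigma.$$

Then $\Lambda'\prec\sigma$ by (3.7). By (3.6),

$$n^{-2}\|R'\|_{HS}^2\prec\frac{y+\sigma}{n\eta}\le2\sigma\Psi.\tag{6.1}$$

**Lemma 8.** There is a constant $\epsilon_0>0$ with the following property. Let $W$ be a statistic and $W'$ a function of $\mathcal G'$, both with values in $[n^{-C},n^C]$. If $|W-W'|\le\epsilon_0W'$ w.o.p., then $\mathbf E[W\Upsilon^2]\prec\sigma^2\,\mathbf EW$.

*Proof.* Normalize so that $\mathbf EW=1$. Put

$$X=\mathbf E[W\Upsilon^2],\qquad\mathcal E=n^\epsilon\sigma^2+\sigma\sqrt X+\delta^2X.$$

Form the averages that define $Q_e,Q_{fh}$ with $|R_{ab}|^2$ in place of $R_{ab}$. Multiply by $W$ and take expectations. Call the results $V_e,V_{fh}$. Define $V_e',V_{fh}'$ in the same way from $W',R'$. By (5.3), each of these satisfies $V'\le(1+2\epsilon_0)V+C\mathcal E$.

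If $f,h$ lie on different edges of $H$, then (B) and (6.1) give $\mathbf E[W'|Y_{fh}|^2]\le C\mathcal E$. Hence $V_{fh}\le C\mathcal E$, by (A) and (5.1).

Next use (3.3), (A), (5.1) and (B), in that order:

$$V_e\le(1+\epsilon_0)^2|\zeta_e|^4\,\mathbf E\Big[W'\Big|\sum_{e\to f}Y_{ff}\Big|^2\Big]+C\mathcal E\le(1+\epsilon_0)^2|\zeta_e|^4\sum_{e\to f}V_f'+C\mathcal E.$$

In the last step the cross terms have conditional mean $Q_f'\overline{Q_h'}\prec\sigma^2$. The matrix $\zeta(\rho)^4K$ has spectral radius less than $1$. So $V_e\le C\mathcal E$ if $\epsilon_0$ is small.

Finally, (3.2) gives $|Y_{e,je}|\le C\|R'_{o(b_{je})}\|+C/n$. All entries in $\Upsilon$ are now controlled, and (B) gives $X\le C\mathcal E$. This implies $X\le Cn^\epsilon\sigma^2$. ∎

**Lemma 9.** Let $X$ be a statistic and $X'$ a function of $\mathcal G'$. Let $\beta,\mathcal E\in[n^{-C},n^C]$ be deterministic. Suppose that $|X-X'|\le\beta(y+\Upsilon)/(n\eta)$ w.o.p., and that

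$$X=\sum_{f,h}a_{fh}\big(Q_{fh}-g_{o(f)}Q_fQ_h\big)+O_\prec(\mathcal E)$$

with bounded deterministic coefficients $a_{fh}$. Then

$$X\prec\mathcal E+\sigma\Psi+\delta\sigma^2+\sigma\sqrt{\beta\Psi}+\beta\,\frac{y+\delta}{n\eta}.$$

*Proof.* Fix $p$. Put $F=X^{p-1}\bar X^p$, $t=C_p\beta(y+\delta)/(n\eta)$ and $W_k=(|X|+t)^k$. Define $F',W_k'$ from $X'$ in the same way. If $C_p$ is large, Lemma 8 applies to $W_k$ for $k\le2p$. Also

$$|F-F'|\le C_p'\,\beta\,\frac{y+\Upsilon}{n\eta}\,W_{2p-2}.$$

Apply (5.4) to each term of $\mathbf E|X|^{2p}=\mathbf E[FX]$. By (6.1), $T_{fh}'\prec\sigma\Psi$. By (3.7),

$$F'Q_f'Q_h'-FQ_fQ_h\prec\sigma^2|F-F'|+\sigma\Psi|F|.$$

Using Lemma 8 and $\|Z\|\le C(\Upsilon+1/n)$, we obtain

$$\mathbf E|X|^{2p}\prec(\mathcal E+\sigma\Psi+\delta\sigma^2)\,\mathbf EW_{2p-1}+\beta\sigma^2\Psi\,\mathbf EW_{2p-2}.$$

Since $p$ is arbitrary, Hölder's and Markov's inequalities finish the proof. ∎

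**Proposition 10.** Let $\mathbb S\subset\mathbb D$ be good, and closed under increasing $\eta$ within $\mathbb D$. Then $\Lambda\prec\Psi$ on $\mathbb S$.

*Proof.* Suppose that $\Lambda\prec\sigma$, where $\Psi\le\sigma\le\delta$ and $\sigma$ is continuous and nonincreasing in $\eta$. We show that

$$\Lambda\prec\tilde\sigma:=\delta^{1/8}\sigma+\sigma^{3/4}\Psi^{1/4}.$$

Starting from $\sigma=\delta$, a bounded number of such steps gives $\Lambda\prec n^\epsilon\Psi$ for any fixed $\epsilon$.

Lemma 9, with $X=Q_{fh}$, $\beta=C$ and $\mathcal E=\sigma^2$, gives

$$Q_{fh}\prec\sigma^{3/2}+\frac{y+\delta}{n\eta}\le3\delta^{1/2}\sigma.\tag{6.2}$$

If $|u|\ge\delta^{1/4}$, then (3.4) and (2.2) give $\Lambda\prec\delta^{1/4}\sigma$, as required.

Now let $|u|\le\delta^{1/4}$, and put $\xi=(m-m_*)/\alpha$. The kernel of $I-\mathcal L$ is spanned by $r$. So (3.4), (3.5) and (6.2) give

$$Q=\xi r+O_\prec\big((|u|+\delta^{1/2})\sigma\big).\tag{6.3}$$

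Pair (3.4) with $l$. Use Lemma 3(3), and note that $l^T(I-\mathcal L(z))=O(|u|)$. This shows that $X=\varkappa\,\xi(2u-\xi)$ has the form required in Lemma 9, with $\mathcal E=\delta^{1/4}\sigma(|u|+\sigma)$. By (5.3), we may take $\beta=n^\epsilon(|u|+\sigma)$. Thus

$$\xi(2u-\xi)\prec\delta^{1/4}\sigma(|u|+\sigma)+\sigma\Psi+\sigma\sqrt{(|u|+\sigma)\Psi}\le C\tilde\sigma(|u|+\tilde\sigma).$$

Hence $\min(|\xi|,|\xi-2u|)\le n^\epsilon\tilde\sigma$ w.o.p. All quantities are $n^C$-Lipschitz in $z$, so this holds simultaneously along each vertical segment of $\mathbb S$.

Move down such a segment. Where $|u|\ge\delta^{1/4}$, we already know that $|\xi|\le n^\epsilon\tilde\sigma$. By continuity this persists while $|u|>2n^\epsilon\tilde\sigma$. Once $|u|\le2n^\epsilon\tilde\sigma$, the same inequality holds further down, by monotonicity. There both alternatives give $|\xi|\le5n^\epsilon\tilde\sigma$. Now (6.2) and (6.3) give $\Lambda\prec\tilde\sigma$. ∎

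**Proposition 11.** The whole of $\mathbb D$ is good. Hence $\Lambda\prec\Psi$ and $\mathbf E\Upsilon^2\prec\Psi^2$ on $\mathbb D$.

*Proof.* First let $\eta\ge n^{-1/4}$. Let $\bar\Theta(z)$ be the mean of $\Theta(z)$ over all configurations, with no girth condition. By (3.7), a switching changes $\Theta$ by $O(1/(n\eta))$. Expose the pairs one at a time and apply the Azuma–Hoeffding inequality. It shows that $|\Theta-\bar\Theta|>n^{-1/8}$ for at most a fraction $2\exp(-n^{1/4}/C)$ of all configurations. By Lemma 4(3), $|\Theta-\bar\Theta|\le n^{-1/8}$ w.o.p. under $\mathbb P$, and so under $\mathbf P$.

At $\eta=C_0$ we have $\|\zeta K\|\le C/C_0$. If $C_0$ is large, iterating (3.2) gives $\|R_v\|=O(1/n)$ whenever the ball of radius $4L$ around $v$ is a tree. So $\bar\Theta\le n^{-0.9}$ at this height.

Let $\mathbb S$ consist of those $z$ with $\eta\ge n^{-1/4}$ for which $\bar\Theta\le n^{-1/10}$ on the segment from $z$ up to height $C_0$. This set is good. By (A), Proposition 10 and Lemma 8 with $W=1$, we have $\mathbf E\Theta\prec\Psi\le Cn^{-3/8}$ on $\mathbb S$. So in fact $\bar\Theta\le2n^{-1/8}$ on $\mathbb S$. By continuity of $\bar\Theta$, the set $\mathbb S$ contains every $z\in\mathbb D$ with $\eta\ge n^{-1/4}$.

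Now suppose that the part of $\mathbb D$ with height at least $\eta_1$ is good, where $\eta_1\le n^{-1/4}$. Let $z_1=E+i\eta_1$ and $z=E+i\eta$, with $n^{-1/100}\eta_1\le\eta\le\eta_1$. The spectral theorem and Proposition 10 bound the trace norm:

$$\tfrac1N\|G(z)-G(z_1)\|_1\le n^{1/100}|\operatorname{Im}m(z_1)|\prec n^{1/100-1/8}.$$

Also $|\zeta(z)-\zeta(z_1)|\le C\sqrt{\eta_1}$, and the entries of $G(z_1)$ are bounded w.o.p. By the definition of $R$, it follows that $\Theta(z)\le\Theta(z_1)+n^{-1/10}$ w.o.p. Fifty such steps reach height $n^{-3/4}$, with $\Theta\le52n^{-1/10}\le n^{-1/15}$ throughout. ∎

**Proposition 12.** For each $\epsilon>0$, w.o.p. $\lambda_1^\varsigma\le\rho+n^{-2/3+\epsilon}$.

*Proof.* We may assume that $\epsilon$ is small. For $n^{-2/3+\epsilon}\le\kappa\le C_0-\rho$, take $z=\rho+\kappa+i\eta$ with $\eta=c'n^{-1/2}\kappa^{1/4}$. Then $|u|\asymp\sqrt\kappa$, $y\le\eta/\sqrt\kappa$ and $\Psi\le Cn^{-1/3-\epsilon/4}$. If the constant $c'$ is small, $|\operatorname{Im}m_*|\le1/(2N\eta)$.

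By (3.4) and (2.2), $uQ_e$ is a bounded linear combination of the $Q_{fh}$, up to $O(1/n)$. Apply Lemma 9 to $X=uQ_e$, with $\sigma=\Psi$, $\beta=C|u|$ and $\mathcal E=\Psi^2$. Together with (6.2) and (3.5), this gives

$$m-m_*\prec\Psi^{3/2}\kappa^{-1/4}+\frac\delta{n\eta}\le\frac{C(n^{-3\epsilon/8}+\delta)}{n\eta}.$$

An eigenvalue within $1/n$ of $\rho+\kappa$ would force $|\operatorname{Im}m|\ge0.9/(N\eta)$, which contradicts these bounds. A union bound over a grid of values of $\kappa$ completes the proof. ∎

## 7. The loop equations

Put $\nu=(\alpha N)^{-2/3}$ and $x_i^\varsigma=(\lambda_i^\varsigma-\rho)/\nu$. Define

$$s_\varsigma(w)=-N\nu\big(m(\rho+\nu w)-m_*(\rho)\big)=\sum_i\frac1{x_i^\varsigma-w}+\text{a real constant}.$$

Write $s=s_\varsigma$, and set

$$\Delta(w,w_1)=\frac{s(w)-s(w_1)}{w-w_1}=\nu^2\operatorname{Tr}G(\rho+\nu w)G(\rho+\nu w_1).$$

On the diagonal, $\Delta(w,w)=\partial_ws(w)$. The loop expression is

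$$\mathcal Q(w;w_1,\dots,w_p)=\big(s(w)^2-w+\partial_ws(w)\big)\prod_{k=1}^ps(w_k)+2\sum_{k=1}^p\partial_{w_k}\Delta(w,w_k)\prod_{i\ne k}s(w_i).$$

Let $\mathbb W_\epsilon=\{w:|w|\le n^\epsilon,\ |\operatorname{Im}w|\ge n^{-\epsilon}\}$.

**Proposition 13.** Fix $p\ge0$. Let $\Phi=1$. If the model is not bipartite, $\Phi$ may instead be a fixed smooth bounded function, with bounded derivatives, of the values of $s_{-\varsigma}$ at finitely many fixed nonreal points. Then, for all small $\epsilon>0$, uniformly over $w,w_1,\dots,w_p\in\mathbb W_\epsilon$,

$$\mathbf E[\Phi\,\mathcal Q(w;w_1,\dots,w_p)]=O(\delta^{1/2}n^{C\epsilon}),$$

where $C$ does not depend on $\epsilon$.

*Proof.* Put $z=\rho+\nu w$ and $F=\Phi\prod_ks(w_k)$. Define $s'$ and $F'$ by replacing $m$ with $m'$, keeping $N$ and $\nu$ unchanged. Parameters in the lower half-plane are handled by conjugation.

Write $\simeq$ for equality up to $O(\delta^{1/2}n^{-2/3+C\epsilon})$. In this proof, $\Upsilon$ denotes $n^{-1/3}$ plus the sum of the earlier quantities $\Upsilon$ over all parameters and signs involved.

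At all these parameters, $|u|,|y|,\Psi\le n^{-1/3+C\epsilon}$. Proposition 11 and (5.3) give, w.o.p.,

$$|s|+|F|\le n^{C\epsilon},\qquad|s-s'|+|F-F'|\le n^{C\epsilon}\Upsilon,\qquad\Upsilon\le C\delta.$$

They also give $\mathbf E\Upsilon^2\le n^{-2/3+C\epsilon}$. So any term bounded by $n^{C\epsilon}\Upsilon^3$ has expectation $\simeq0$. The bounds on $F$ hold also for its first partial derivatives in the variables $s_\pm(\cdot)$.

*Step 1: the averages $T$.* Let $z_1=\rho+\nu w_1$ be any parameter with $w_1\in\mathbb W_{2\epsilon}$, carrying its own sign $\varsigma_1$. In bipartite models take $\varsigma_1=\varsigma$. We claim that

$$\mathbf E[F'T_{fh}'(z,z_1)]\simeq1_{\varsigma_1=\varsigma}\ \nu\,r_fr_h\,\mathbf E[F\Delta(w,w_1)].\tag{7.1}$$

Call the left side $t_{fh}$. It is symmetric, depends only on colours, and is $O(n^{-2/3+C\epsilon})$.

Take two vertices of any given types, one in each half of $H$. Let $f,f_1$ be ports at the first and $h,h_1$ ports at the second. By (5.1), (B) and $R'\Pi'=0$,

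$$\mathbf E[FZ_{fh}(z)Z_{f_1h_1}(z_1)]\simeq\mathbf E[F'Y_{fh}(z)Y_{f_1h_1}(z_1)]\simeq1_{f=f_1}1_{h=h_1}\,t_{fh}.\tag{7.2}$$

By (A), the left side computes the corresponding average over all pairs of vertices of these types. In particular, $\mathbf E[FT_{fh}]\simeq t_{fh}$.

For $b\ne Ja$, (3.2) gives $R_{ab}=\varsigma\zeta_a\sum_{a\to x}R_{xb}+O(1/n)$. Substitute this into both factors of $T_{eh}$ and use (7.2). We get

$$t_{eh}\simeq\varsigma\varsigma_1\,\zeta_e(z)\zeta_e(z_1)\sum_{e\to f}t_{fh}\simeq\varsigma\varsigma_1(\mathcal Lt)_{eh}.$$

If $\varsigma_1\ne\varsigma$, Lemma 3(4) gives $t\simeq0$. If $\varsigma_1=\varsigma$, Lemma 3(2) and symmetry give $t\simeq\theta\,rr^T$ for a scalar $\theta$. To find $\theta$, express $G$ through $R$ by (3.1), and use (7.2) again:

$$N^{-2}\,\mathbf E[F\operatorname{Tr}G(z)G(z_1)]\simeq|V(B)|^{-2}\sum_{f,h}g_{o(f)}^2g_{o(h)}^2t_{fh}\simeq\alpha^2\theta.$$

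Since $\nu^3=(\alpha N)^{-2}$, this proves (7.1). The same proof applies when $F$ is replaced by one of its first partial derivatives.

*Step 2: the change of $F$.* Recall that $\overline{s_\pm(w)}=s_\pm(\bar w)$. By Taylor's formula, up to $O(n^{C\epsilon}\Upsilon^2)$, the difference $F-F'$ is a finite sum of terms

$$F_1'\cdot\big(s_{\varsigma_1}(w_1)-s_{\varsigma_1}'(w_1)\big),$$

where $F_1$ is the corresponding partial derivative.

Let $S=R\iota^Tg^2\iota R=D\iota^TG^2\iota D$. By (3.6), all entries of $\nu S'$ are at most $n^{C\epsilon}$. Those indexed by the ports $b_i$ are at most $n^{C\epsilon}\Upsilon$. So (5.2) and (3.1), applied at $z_1$, give

$$s_{\varsigma_1}(w_1)-s_{\varsigma_1}'(w_1)=-\nu\sum_{i,k}\Omega_{ik}S'_{b_ib_k}+O(n^{C\epsilon}\Upsilon^2).$$

Let $f\ne h$ be ports at a vertex $v$ of $H$. Multiply by $F_1'Z_{fh}(z)$, replace $Z$ by $Y$, and average by (B). As in Lemma 7, only $\{i,k\}=\{f,h\}$ survives. The result is

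$$\simeq-2g_v\,\nu\,\mathbf E\big[F_1'\,\langle R_{ab}'(z)S_{ab}'(z_1)\rangle\big],\tag{7.3}$$

where $\langle\cdot\rangle$ averages over $a,b$ coloured like $f,h$.

Differentiating the definition of $R$ and using (2.2) gives, w.o.p.,

$$\|\partial_zR+S\|_{HS}\le C|u|^{-1}(\sqrt n+\|G\|_{HS})\le n^{1+C\epsilon}.$$

The same holds in $\mathcal G'$, and $\|R'\|_{HS}\le n^{2/3+C\epsilon}$. So replacing $S'$ by $-\partial_{z_1}R'$ in (7.3) costs only $n^{-1+C\epsilon}$. Hence (7.3) is $\simeq2g_v\mathbf E[F_1'\,\partial_{w_1}T_{fh}'(z,z_1)]$.

With the test function $F_1$ held fixed, both sides of (7.1) are analytic in $w_1$. By Cauchy's estimate we may differentiate (7.1). Terms with $\varsigma_1\ne\varsigma$ then disappear. With $F_k=\Phi\prod_{i\ne k}s(w_i)$, we conclude that

$$\mathbf E[(F-F')Z_{fh}]\simeq2\nu\,g_vr_fr_h\sum_{k=1}^p\mathbf E[F_k\,\partial_{w_k}\Delta(w,w_k)].\tag{7.4}$$

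*Step 3: conclusion.* Insert (6.3), (7.1) and (7.4) into (5.4). By (5.3), primes may be dropped in the product $F'Q_f'Q_h'$. We obtain $\mathbf E[FQ_{fh}]\simeq g_vr_fr_h\,\mathcal K$, where

$$\mathcal K=\mathbf E\Big[F\big(\xi^2+\nu\,\partial_ws(w)\big)+2\nu\sum_kF_k\,\partial_{w_k}\Delta(w,w_k)\Big].$$

Pair (3.4) with $l$, multiply by $F$ and take expectations. By (6.3) and Lemma 3(3),

$$2\varkappa u\,\mathbf E[F\xi]\simeq\varkappa\,\mathcal K.$$

Finally, Lemma 3(1) gives $\xi=u-\sqrt\nu\,s(w)+O(|u|^2)$, and $u^2=\nu w$. So w.o.p.

$$\xi^2-2u\xi=\nu\big(s(w)^2-w\big)+O(n^{-1+C\epsilon}).$$

Dividing by $\varkappa\nu$ proves the proposition. ∎

## 8. Proof of Theorem 1

We use the following special case of [BH, Theorem 1.12], with $\beta=1$.

**Theorem (Bourgade–Huang).** Let $s_n(w)=a_n+\sum_i(x_{n,i}-w)^{-1}$, where $a_n$ is real and $\{x_{n,i}\}$ is a random finite real point configuration. Suppose that $s_n(w)$ has finite moments of all orders. Form $\mathcal Q$ from $s_n$ as above. Suppose that, for every $p\ge0$, we have $\mathbb E\,\mathcal Q(w;w_1,\dots,w_p)\to0$ uniformly for arguments in compact subsets of $\mathbb C\setminus\mathbb R$. Then $\sum_i\delta_{x_{n,i}}$ converges in law, for the vague topology, to the Airy$_1$ point process.

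By §5, it suffices to prove Theorem 1 under $\mathbf P$. Item 3 is Proposition 12. Proposition 13 with $\Phi=1$ shows that each process $\mu_\varsigma=\sum_i\delta_{x_i^\varsigma}$ converges vaguely in law to Airy$_1$. For item 1, it remains to show that no point escapes to $+\infty$.

*Tightness of the top point.* We use a moment argument in the style of [BMP]. For an integer $1\le x\le n^\epsilon/2$, put

$$w=x+\tfrac i2x^{1/4},\qquad X=x^{-1/4}\big(s(w)^2-w\big).$$

Then $\operatorname{Im}\sqrt w\le\frac14x^{-1/4}$ and $\min_\pm|s(w)\mp\sqrt w|\le x^{-1/4}|X|$. Hence

$$\operatorname{Im}s(w)\le x^{-1/4}\big(\tfrac14+|X|\big),\qquad|s(w)|\le C\sqrt x\,(1+|X|).\tag{8.1}$$

A point of $\mu_\varsigma$ within $1/2$ of $x$ forces $\operatorname{Im}s(w)\ge x^{-1/4}$, and so $|X|\ge3/4$.

By linearity, Proposition 13 applies with the test function $X\bar X^2$, which is a polynomial in $s(w)$ and $s(\bar w)$. For $w_1\in\{w,\bar w\}$ we have

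$$|\partial_ws(w)|\le\frac{\operatorname{Im}s(w)}{\operatorname{Im}w},\qquad|\partial_{w_1}\Delta(w,w_1)|\le\frac{\operatorname{Im}s(w)}{(\operatorname{Im}w)^2}.$$

Together with (8.1), this yields

$$\mathbf E|X|^4\le Cx^{-3/4}\,\mathbf E\big(|X|^2+|X|^4\big)+O(\delta^{1/2}n^{C\epsilon}).$$

So for $x$ larger than a constant,

$$\mathbf E|X|^4\le Cx^{-3/2}+O(\delta^{1/2}n^{C\epsilon}).\tag{8.2}$$

Choose $\epsilon$ small, apply Markov's inequality, and sum over $M\le x\le n^\epsilon/2$. Proposition 12, with $\epsilon/2$, excludes larger points. We obtain

$$\limsup_{n\to\infty}\mathbf P(x_1^\varsigma>M)\le CM^{-1/2}.$$

The Airy$_1$ process is simple and has infinitely many points. So this bound and vague convergence give the joint convergence of the $k$ largest points. This proves item 1.

*Independence.* Suppose that the model is not bipartite. Let $\Phi\ge1$ be a function of values of $s_-$, as in Proposition 13. Under the tilted law $\Phi\,d\mathbf P/\mathbf E\Phi$, the function $s_+$ still satisfies the hypotheses of the Bourgade–Huang theorem. Hence, for every bounded vaguely continuous $\varphi$,

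$$\mathbf E[\Phi\,\varphi(\mu_+)]-\mathbf E[\Phi]\;\mathbf E[\varphi(\mu_+)]\to0.\tag{8.3}$$

Adding a constant to $\Phi$ removes the restriction $\Phi\ge1$.

Let $f$ be continuous with compact support, and let $\epsilon'>0$. Then $f$ can be approximated within $\epsilon'/(1+x^2)$ by a finite linear combination of Poisson kernels $\operatorname{Im}(x-w)^{-1}$. The integral of such a kernel against $\mu_-$ is $\operatorname{Im}s_-(w)$. Moreover $\int(1+x^2)^{-1}d\mu_-$ is tight, by (8.1) and (8.2) at one fixed $w$. Therefore (8.3) extends to $\Phi=\exp(i\int f\,d\mu_-)$.

So $\mu_+$ and $\mu_-$ converge jointly to independent Airy$_1$ processes. With tightness of the top points, this proves item 2. ∎

Corollary 2 follows because a configuration is Ramanujan exactly when $x_1^+\le0$ and $x_1^-\le0$, and $F_1$ is continuous. In Examples 2 and 3, each simple graph arises from the same number of configurations.
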